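# Connectivity of the classifying space of real-analytic foliations in codimension greater than one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Haefliger's classifying space for framed real-analytic foliations of codimension $q\ge2$ is $(q+1)$-connected. This extends the connectivity theorem of Mather and Thurston to the analytic class and improves Haefliger's bound by two. It follows that every $2$-plane field on a manifold of dimension at least $4$ is homotopic to the tangent field of a real-analytic foliation.

## 1. Introduction

A *real-analytic foliation* of codimension $q$ is given by local analytic submersions to $\mathbb R^q$ that differ by analytic changes of coordinates in the target.

Its homotopy-theoretic counterpart is an *analytic Haefliger structure*, in which the local maps need not be submersions. These structures are classified by a space $B\Gamma_q^\omega$, and their normal bundles by a map $B\Gamma_q^\omega\to BGL_q$. The homotopy fibre $F_q^\omega$, also written $B\overline\Gamma{}_q^\omega$, classifies structures with a framed normal bundle. Its homotopy groups contain the obstructions to realizing a given bundle as a normal bundle. The space $F_q^\infty$ is defined in the same way with smooth changes of coordinates.

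The study of these groups began with Haefliger [H2, H3], who proved that $F_q^\infty$ is $q$-connected. Mather [Ma] for $q=1$ and Thurston [T1] in general showed that it is $(q+1)$-connected. Thurston deduced that every $2$-plane field on a manifold of dimension at least $4$ is homotopic to a smooth foliation [T2, MV]. See [N] for a survey, including the Haefliger–Thurston conjecture that $F_q^\infty$ is $2q$-connected.

Much less is known in the analytic class. In codimension one these results are false. Closed simply connected manifolds have no analytic codimension-one foliations [H1], and $F_1^\omega$ is aspherical with non-trivial fundamental group [H3]. Recent work on its homology is in [KMM].

For $q\ge2$, Haefliger's argument shows that $F_q^\omega$ is $(q-1)$-connected, and we know of no better bound in the literature. In the smooth class the next two steps use cut-off functions, first to extend vector fields and then to fragment diffeomorphisms. Herman [He] and Tsuboi [Ts] proved perfectness theorems for analytic diffeomorphism groups of tori and of certain manifolds with circle actions. Without fragmentation, however, these do not pass directly to $F_q^\omega$.

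**Theorem 1.1.** *For every $q\ge2$ the space $F_q^\omega$ is $(q+1)$-connected.*

**Corollary 1.2.** *Let $q\ge2$.*

1. *Every rank $q$ vector bundle over a complex of dimension at most $q+2$ is the normal bundle of an analytic Haefliger structure. Over a complex of dimension at most $q+1$, two such structures with isomorphic normal bundles are homotopic.*
2. *There is an analytic foliation of codimension $q$ whose normal bundle has $p_1^{\lfloor q/2\rfloor}\ne0$ in rational cohomology.*

Bott [Bo] showed that the rational Pontryagin ring of the normal bundle vanishes in degrees above $2q$. By part 2, this range cannot be improved for analytic foliations.

**Theorem 1.3.** *Let $M$ be an analytic $n$-manifold. If $n\ge4$, every $2$-plane field on $M$ is homotopic to the tangent field of an analytic foliation. If $M$ is open and $n\ge5$, the same holds for $3$-plane fields.*

The proof of Theorem 1.1 rests on an idea of Borman, Eliashberg and Murphy [BEM, Section 8]. They rescale a contact extension problem until all cells of a lattice can be treated with a fixed finite list of models. We use this device in place of fragmentation. After rescaling and a homotopy, a cycle in $F_q^\omega$ becomes a small perturbation of one periodic model.

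In degree $q+1$ the model is a flow that splits along closed transversals into pieces of suspensions of torus diffeomorphisms. This property survives perturbations of a size that does not depend on the lattice. On suspensions, Arnold's conjugacy theorem removes the obstruction, as in Herman's work.

The model uses further borrowed ideas. Filling a hole by spinning along a circle direction goes back to Thurston [T2]; see also [Me]. Trapping orbits with mirror-symmetric plugs is due to Wilson [W], and Honda and Huang [HH] use plugs to make flows gradient-like.

**Plan of the paper.** Section 2 collects the basic notions. In Section 3 we state four propositions and deduce the theorems from them. Section 4 contains the local filling construction. The universal model is built in Section 5, the reduction to it is carried out in Section 6, and its perturbations are compared in Section 7. Section 8 is needed only for Theorem 1.3. Section 9 contains an example and some remarks.

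## 2. Basic notions

### 2.1. Notation and conventions

Throughout, $q\ge2$ and $F=F_q^\omega$. Maps are smooth unless they are called analytic. Analytic structures on a smooth manifold are compatible with its smooth structure.

A *$\Gamma$-structure* $H$ on $M$ consists of local maps $f_i:U_i\to\mathbb R^q$ and a locally constant cocycle of germs $\gamma_{ij}$ of analytic diffeomorphisms with $f_i=\gamma_{ij}\circ f_j$. It has a normal bundle $\nu(H)$, and the maps $df_i$ define its *differential* $dH:TM\to\nu(H)$. If $H$ is framed, we regard $dH$ as a map to $\mathbb R^q$. A *homotopy* is a $\Gamma$-structure on $M\times[0,1]$.

A map $w$ to an analytic $q$-manifold $B$ defines a structure $w^*B$. This structure is unchanged when $w$ is composed with an analytic local diffeomorphism.

We call $H$ *regular* if $dH$ is onto. A regular structure is a smooth, transversely analytic foliation. On a $q$-manifold it is just an analytic structure. On a $(q+1)$-manifold, with its leaves oriented by a vector field, we call it a *flow*. A flow induces an analytic structure on every transverse hypersurface.

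We use three standard facts.

**(A)** Smooth maps between analytic manifolds, and smooth vector fields on them, can be approximated by analytic ones in the strong $C^1$ topology [Gr; Hi, Chapter 2]. In particular, two analytic structures on a closed manifold differ by a diffeomorphism arbitrarily $C^1$-close to the identity.

**(B)** Every $\Gamma$-structure on $M$ has the form $s^*\mathcal G$, where $s:M\to E$ is a map to an analytic manifold with an analytic foliation $\mathcal G$ of codimension $q$ [H2].

**(C)** (Gromov–Phillips; see [H2] and [EM3, §7.2].) If $M$ is open, the space of maps $M\to E$ transverse to $\mathcal G$ is weakly equivalent to the space of pairs consisting of a map $s$ and an epimorphism $TM\to s^*\nu(\mathcal G)$. For any $M$, such a pair can be made the differential of a transverse map near a given polyhedron of positive codimension, by a homotopy that moves $s$ arbitrarily little in $C^0$.

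### 2.2. Difference classes

Suppose that $F$ is $q$-connected, as will be known when this subsection is used. Put $\pi=\pi_{q+1}(F)$. Let $H,H'$ be structures on $M$ whose normal bundles are oriented and identified. The primary obstruction to a homotopy between them that respects the identification is a class
$$\delta(H,H')\in H^{q+1}(M;\pi).$$
It is natural, additive and homotopy invariant. If $M$ is a closed connected oriented $(q+1)$-manifold, we regard it as an element of $\pi$.

The class is also local. Suppose that a hypersurface cuts $M$ into pieces $M_j$, and that $H=H'$ near it, with the identity identification. Then $\delta(H,H')=\sum\delta_j$. Here $\delta_j$ depends only on the data over $M_j$, and it vanishes if the two structures agree there.

Suppose that two flows are directed by fields in one convex set of nowhere zero vector fields. We then identify their normal bundles by linear interpolation of the fields.

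### 2.3. Layerings

Put $\Sigma=T^{q-1}$, and let $\theta\in\mathbb R/\mathbb Z$ be its first coordinate. Let $S$ be a $2$-torus. A *layering* of $\Sigma\times S$ consists of

- a cooriented closed $1$-manifold $C\subset S$ that cuts $S$ into compact subsurfaces $S_1,\dots,S_m$;
- maps $\vartheta_j=\pm\theta+\kappa_j:\Sigma\times S\to\mathbb R/\mathbb Z$, where $\kappa_j:S\to\mathbb R$ and the sign depends on $j$.

Each $\vartheta_j$ is a trivial fibration with fibre $T^q$.

A vector field $X$ is *compatible* with the layering if it is positively transverse to $\Sigma\times C$ and $d\vartheta_j(X)>0$ on $\Sigma\times S_j$ for every $j$. Compatible fields form a convex $C^0$-open set. A flow is compatible if it is directed by a compatible field. Layerings lift to finite covers of $S$.

## 3. Proof of Theorems 1.1 and 1.3

### 3.1. The universal model

Let $k\in\{1,2\}$. A function $h:T^k\to\mathbb R$ defines a framed structure
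$$H_h=(\mathrm{id}\times h)^*(\Sigma\times\mathbb R)\quad\text{on }\Sigma\times T^k.$$

**Proposition 3.1.** *There are a function $h$, a closed cube $D\subset T^k$ and a regular structure $\mathcal M$ on $\Sigma\times T^k$ such that $\mathcal M$ is homotopic to $H_h$ by a homotopy supported in $\Sigma\times\operatorname{Int}D$. For $k=2$, $\mathcal M$ can be taken to be a flow compatible with a layering.*

Fix these data, and frame $\mathcal M$ by means of the homotopy. Put $T^k_N=\mathbb R^k/N\mathbb Z^k$. Let $\mathcal M_N$ be the lift of $\mathcal M$ under the covering $T^k_N\to T^k$. Distances on $\Sigma\times T^k_N$ are measured in the lifted metric. We also have the rescaling diffeomorphism $T^k_N\to T^k$, $b\mapsto b/N$.

**Proposition 3.2.** *Let $H$ be a framed structure on $\Sigma\times T^k$, and let $\varepsilon>0$. For large $N$, the pull-back of $H$ under rescaling is homotopic to a framed regular structure $\mathcal F$ with $\|d\mathcal F-d\mathcal M_N\|_{C^0}<\varepsilon$.*

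### 3.2. Layered flows

**Proposition 3.3.** *Assume that $F$ is $q$-connected. If two flows $\mathcal F,\mathcal F'$ on $\Sigma\times S$ are compatible with the same layering, then $\delta(\mathcal F,\mathcal F')=0$.*

### 3.3. Proof of Theorem 1.1

*Degrees $i<q$.* We recall Haefliger's argument. Pull a framed structure on $S^i$ back to a tubular neighborhood $O\subset\mathbb R^q$ of $S^i$. By (B) and (C) it is homotopic to an analytic structure on $O$, framed by the coordinates of $\mathbb R^q$. By (A) there is a map $j:O\to\mathbb R^q$, analytic for this structure and $C^1$-close to the inclusion. The framed structure is therefore homotopic to $j^*\mathbb R^q$, which is null-homotopic.

*Degree $q$.* Let $\alpha\in\pi_q(F)$. Pull it back by a degree one map $\Sigma\times T^1\to S^q$, and apply Proposition 3.2 with $k=1$ and small $\varepsilon$. Both $\mathcal F$ and $\mathcal M_N$ are analytic structures on a $q$-torus, and their framings are close. By (A) they are homotopic as framed structures.

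The classifying map of $\mathcal M_N$ factors, up to homotopy, through $\Sigma\times\mathbb R$, which has no homology in degree $q$. So the Hurewicz image of $\alpha$ is zero. Since $F$ is $(q-1)$-connected and $q\ge2$, we get $\alpha=0$.

*Degree $q+1$.* We now know that $F$ is $q$-connected. Let $\alpha\in\pi$, and let $H$ be its pull-back by a degree one map $\Sigma\times T^2\to S^{q+1}$. Write $H_0$ for the constant framed structure. Then $\delta(H,H_0)=\alpha$.

Choose $\varepsilon$ so that every bundle map within $\varepsilon$ of $d\mathcal M$ is onto and has kernel directed by a compatible field. The same $\varepsilon$ works for $\mathcal M_N$ and the lifted layering, *for every $N$*. Take $N$ and $\mathcal F$ from Proposition 3.2. Then $\mathcal F$ and $\mathcal M_N$ are compatible with one layering.

Linear interpolation of $d\mathcal F$ and $d\mathcal M_N$ shows that the identification of normal bundles given by the framings is the one of Section 2.2. Hence
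$$\alpha=\delta(\mathcal F,H_0)=\delta(\mathcal F,\mathcal M_N)+\delta(\mathcal M_N,H_0).$$
The first term vanishes by Proposition 3.3. The second is pulled back from $H^{q+1}(\Sigma\times\mathbb R;\pi)=0$. ∎

### 3.4. Proof of Corollary 1.2 and Theorem 1.3

Part 1 of the corollary follows from Theorem 1.1 by obstruction theory.

For part 2, it gives a codimension-two structure on $\mathbb{CP}^2$ with normal bundle $\mathcal O(1)$. Take the product of $m=\lfloor q/2\rfloor$ copies, and add a trivial factor if $q$ is odd. The normal bundle has
$$p_1^m=(e_1^2+\dots+e_m^2)^m=m!\,e_1^2\cdots e_m^2\neq0,$$
where the $e_i$ are the Euler classes of the factors. The foliation $\mathcal G$ of (B) is the required one. ∎

For Theorem 1.3 we need one more statement.

**Proposition 3.4.** *Let $H$ be a $\Gamma$-structure on a $(q+2)$-manifold $M$, and let $e:TM\to\nu(H)$ be an epimorphism. Then $(H,e)$ is homotopic, through such pairs, to $(\mathcal F,d\mathcal F)$ with $\mathcal F$ regular.*

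Let $\tau$ be a plane field as in Theorem 1.3, of codimension $q$. In both cases $M$ has the homotopy type of a complex of dimension at most $q+2$. So $TM/\tau\cong\nu(H)$ for some $H$.

Apply Proposition 3.4 in the first case, and (C) in the second, to the projection $TM\to\nu(H)$. We obtain a regular structure whose tangent field is homotopic to $\tau$. Write it as $s^*\mathcal G$ by (B). An analytic approximation of $s$ is still transverse to $\mathcal G$, and it induces the required foliation. ∎

## 4. Filling of double folds

Our modifications are pulled back from vector fields. They impose only open conditions on the field, so it can be taken analytic.

**Lemma 4.1.** *Let $B$ be an analytic $q$-manifold, $w:O\to B$ a map, and $g:O\to\mathbb R$ a compactly supported function. Let $V$ be a nowhere zero vector field on $B\times\mathbb R$, transverse to $B\times0$. Suppose that $f=(w,g)$ satisfies*
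$$\operatorname{im}df+\mathbb RV=T(B\times\mathbb R)$$
*at every point of $O$. Then $w^*B$ is homotopic, by a homotopy supported in $\operatorname{supp}g$, to a regular structure whose tangent field is arbitrarily close to $df^{-1}(\mathbb RV)$.*

*Proof.* Approximate $V$ by an analytic field $V'$ with the same properties, and let $\mathcal V$ be its orbit foliation. The submanifold $B\times0$ is an analytic transversal, so $(w,0)^*\mathcal V=w^*B$. The structures $(w,tg)^*\mathcal V$, $t\in[0,1]$, give the homotopy. ∎

### 4.1. A planar construction

Let $p\ge0$, and let $Q$ be a non-degenerate quadratic form on $\mathbb R^p$. In this section
$$c(z)=z^3-3z,\qquad h(z,x)=c(z)+Q(x),\qquad I=[-1,1]\times0\subset\mathbb R\times\mathbb R^p,$$
and $U$ is an arbitrary open neighborhood of $I$.

Let $g\in C_c^\infty(U)$ be equal to $2+z$ on a neighborhood $U_0$ of $I$. Consider the map $\varphi=(h,g)$ to the $(u,v)$-plane. Call a point $\xi$ *critical* if $d\varphi_\xi$ is not onto. The critical points in $U_0$ are those with $x=0$.

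Since $dh\ne0$ off $I$, the image of $d\varphi_\xi$ at a critical point is a line. It is the kernel of the covector
$$\ell_\xi=\begin{cases}dv-\lambda\,du&\text{if }\xi\notin I\text{ and }dg=\lambda\,dh\text{ at }\xi,\\ c'(z)\,dv-du&\text{if }\xi=(z,0)\in U_0.\end{cases}$$
Where both formulas apply we have $c'>0$, and they differ by a positive factor. After normalization, $\ell_\xi$ is therefore continuous on the critical set.

**Lemma 4.2.** *There are such a function $g$ and a planar vector field $W$, equal to $\partial_v$ near $\{v=0\}$, with*
$$\ell_\xi\big(W(\varphi(\xi))\big)>0\quad\text{at every critical point }\xi.\tag{4.1}$$
*In particular, $\operatorname{im}d\varphi+\mathbb RW=\mathbb R^2$ everywhere.*

*Proof.* Start with any $g$ as above. The map $\varphi$ embeds $I$ onto an arc $A\subset\{1\le v\le3\}$, and no critical point of $U_0\setminus I$ is mapped to $A$. The remaining points mapped near $A$ lie in a compact subset of $U\setminus I$.

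By the jet and multijet transversality theorems, a small perturbation of $\varphi$ with compact support in $U\setminus I$ gives two properties on $U\setminus I$:

1. $\varphi$ is transverse to $A$;
2. no two critical points have the same image on $A$.

For the second, note that pairs of critical points of a generic map form a $2$-dimensional set, while having a common image on $A$ is a condition of codimension $3$. Since $h$ is a submersion off $I$, the perturbation of $h$ can be undone by a compactly supported diffeomorphism of $U\setminus I$. So we may assume that only $g$ has changed. Shrink $U_0$ accordingly.

At each point $y$ of the plane, (4.1) defines a convex set of permitted values of $W(y)$. If $y\notin A$, this set contains $\partial_v$. If $y\in A$, there is one inequality coming from $I$ and at most one other. By property 1 the two covectors are independent, so the set is again non-empty.

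A vector permitted at $y\in A$ is also permitted nearby, because $\operatorname{supp}g$ is compact and $\ell_\xi$ is continuous. A partition of unity now gives $W$, equal to $\partial_v$ outside a small neighborhood of $A$. ∎

### 4.2. Spinning

Let $P$ be a $(q-1)$-manifold. Consider a map $(\sigma,t,x)\mapsto(\sigma,G(\sigma,t,x))$ on an open subset of $P\times\mathbb R\times\mathbb R^p$, with $\partial_xG\neq0$ for $x\ne0$.

A *regularization* of its differential is an epimorphism $(d\sigma,\eta)$, where $\eta$ is a $1$-form with the following properties:

- $\eta=dG$ outside a compact set;
- $\eta$ agrees with $dG$ on the $x$-directions;
- $\eta(\partial_t)>0$ along $x=0$.

Regularizations form a convex set.

**Proposition 4.3.** *Let $P$ be closed and carry a nowhere zero vector field $\zeta$. Let $B\subset P\times\mathbb R$ be an open set with any analytic structure, containing the image of $w=\mathrm{id}\times h$ on $P\times U$. Then $w^*B$ is homotopic, with compact support, to a regular structure $\mathcal F$. The homotopy is covered by a compactly supported homotopy of epimorphisms from a regularization of $dw$ to $d\mathcal F$.*

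*Proof.* Take $g$ and $W$ from Lemma 4.2, and put $V=\zeta+W$ on $B\times\mathbb R\subset P\times\mathbb R^2$. This field has no zeros, although $W$ may have some. Lemma 4.1 gives $\mathcal F$.

For the last assertion we first compute with $V$ itself. Let $L:TU\to\mathbb R^2$ be a bundle map and $a:U\to\mathbb R^2$ a map. Call $(L,a)$ *admissible* if $\operatorname{im}L+\mathbb Ra=\mathbb R^2$. An admissible pair defines an epimorphism $\mathrm{id}\oplus L$ onto $(TP\oplus\mathbb R^2)/\mathbb R(\zeta+a)$. Projection along $\zeta+a$ identifies all these quotients with one bundle $\zeta^\perp\oplus\mathbb R^2$. In particular, it identifies the normal bundles along the homotopy $(w,tg)$.

Choose $\psi\in C_c^\infty(U_0)$ with $c'+\psi>0$ on the axis, and put $\eta=dh+\psi\,dz$. The regularization $(d\sigma,\eta)$ corresponds to the pair $((\eta,0),\partial_v)$. The differential of the new foliation corresponds to $(d\varphi,W\circ\varphi)$. These pairs are joined by three consecutive paths, $s\in[0,1]$:
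$$\big((\eta,\ s\,dg),\ \partial_v\big),$$
$$\big((\eta-s\psi\,dg,\ dg),\ \partial_v-s\psi\,\partial_u\big),$$
$$\big(d\varphi,\ (1-s)(\partial_v-\psi\,\partial_u)+s\,W\circ\varphi\big).$$

The first is admissible because $\eta$ never vanishes. The second arises from the end of the first by the shears $(u,v)\mapsto(u-s\psi v,v)$. The third is admissible by (4.1), since also $\ell_\xi(\partial_v-\psi\partial_u)>0$ at every critical point. All three are constant off $\operatorname{supp}g$.

It remains to pass from $V$ to its analytic approximation $V'$. Identify both normal bundles with a complement of $V$ that is tangent to $B\times0$ along $B\times0$. The two differentials are then close, and equal off $P\times\operatorname{supp}g$. Linear interpolation joins them. ∎

## 5. Construction of the universal model

In this section we prove Proposition 3.1.

Choose a function $a$ on the circle with exactly two critical points. We require that $a=z^3-3z$ in a coordinate $z$ on a neighborhood of an arc joining them. For $k=1$, take $h=a$ and apply Proposition 4.3 with $P=\Sigma$ and $\zeta=\partial_\theta$. From now on $k=2$.

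### 5.1. Removing the critical points

Let $h(s,t)=a(s)+b(t)$, where $b$ is a Morse function with two critical points. The four critical points of $h$ lie in two disjoint rectangles, in which
$$h=z^3-3z\pm x^2+\mathrm{const}.$$
Choose $\Lambda=\{s=s_0\}\cup\{t=t_0\}$ disjoint from the closures of these rectangles. All modifications will take place in the open square $T^2\setminus\Lambda$, and hence in some closed square $D$.

Apply Lemma 4.2 in each rectangle. Perturb $W$ to an analytic field whose zeros in $\varphi(\operatorname{supp}g)$ are hyperbolic, keeping (4.1) and transversality to $\{v=0\}$. Then use Lemma 4.1 with the analytic field $V=\partial_\theta+W$.

We obtain a flow $\mathcal M'$. Over the rectangles it is directed by
$$X_0+J\,\partial_\theta,\qquad J=\det d\varphi,\qquad X_0=\operatorname{adj}(d\varphi)\,(W\circ\varphi),\tag{5.1}$$
where $\operatorname{adj}$ denotes the adjugate matrix. Indeed, $d\varphi(X_0)=J\cdot W\circ\varphi$. Also, $X_0\neq0$ where $J=0$, by (4.1).

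Off $\operatorname{supp}g$, the field $X_0$ is a positive multiple of the Hamiltonian field of $h$. So, after multiplication by a positive function, $\mathcal M'$ is directed globally by a field $X_0+J\partial_\theta$, with $X_0$ and $J$ defined on $T^2$.

The zeros of $X_0$ are the preimages of the zeros of $W$. They are hyperbolic, and $J\ne0$ at each of them. No arc of an orbit of $X_0$ lies in $\Lambda$, since $h$ is not constant on any arc of $\Lambda$.

### 5.2. Plugs

Consider a flow box of $X_0$ with coordinates $(u,s)\in(-2,2)^2$, and normalize the directing field to $\partial_s+J\partial_\theta$. Choose a function $\mu(u,s)$ with $\partial_s\mu=J$. Over the box, $\mathcal M'=w^*B$, where $B=\Sigma\times(-2,2)$ carries the induced analytic structure and
$$w(\sigma,u,s)=(\sigma-\mu\,\partial_\theta,\ u).$$

Let $g=\beta(u^2+s^2)$, where $\beta'<0$ on $[0,1)$ and $\beta=0$ on $[1,\infty)$. The map $\varphi=(u,g)$ folds the open unit disc along $s=0$. It sends each open half-disc diffeomorphically onto
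$$R=\{0<v<\beta(u^2)\}.$$

Given $[u_-,u_+]\subset(-1,1)$, modify $\partial_v$ in a compact subset of $R$ by creating a hyperbolic sink and a hyperbolic saddle. We do this so that the resulting field $W$ has, besides its zeros, exactly the following orbits in $R$.

- Orbits entering through the bottom at $u\in(u_-,u_+)$ tend to the sink.
- The two orbits entering at $u_\pm$ tend to the saddle.
- The other entering orbits leave through the top.
- One unstable separatrix of the saddle tends to the sink, and the other leaves through the top.

Lemma 4.1 applies to $w$, $g$ and $V=\partial_\theta+W$. As in (5.1), the line field $df^{-1}(\mathbb RV)$ is directed by a field of the form $\widehat X_0+\widehat J\partial_\theta$. On the half $s<0$ the orbits of $\widehat X_0$ are those of $W$. On the half $s>0$ they are the mirror images, with time reversed.

There are four new hyperbolic zeros, and at each of them $\widehat J=\partial_sg\neq0$. Orbits entering at $u\in[u_-,u_+]$ converge to a zero, and those leaving at such $u$ come from a zero. Every other entering orbit leaves at the value of $u$ at which it entered. The two saddles are joined by one orbit. We call $[u_-,u_+]\times0$ the *trapping arc* of this plug.

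### 5.3. The layering

Choose disjoint small neighborhoods of the zeros of $X_0$ with two properties. Each contains no complete orbit other than the zero, and any half-orbit staying in it converges to the zero. Let $K$ be the compact complement of these neighborhoods.

There are finitely many disjoint transverse arcs in $T^2\setminus\Lambda$ such that every orbit segment of duration $1$ starting in $K$ meets the interior of one of them. To see this, cover $K$ by finitely many compact sets, each of whose orbits cross a small flow box within time $1$, and treat the boxes in turn. Each of these orbits contains a point of the box off $\Lambda$ and off the arcs already chosen. Take short transversals through such points. Finitely many suffice, and they can be placed at distinct heights in the box.

An orbit meets an arc in a countable set. So we may enlarge the arcs slightly to put their endpoints on pairwise distinct orbits, none of which is a separatrix. Insert disjoint thin plugs with these trapping arcs. Denote the resulting field again by $\widehat X_0+\widehat J\partial_\theta$.

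*Every orbit of $\widehat X_0$ converges to a zero in both time directions.* Indeed, an orbit that is not trapped by a plug follows an orbit of $X_0$. A half-orbit of $X_0$ that does not converge to a zero returns to $K$ at arbitrarily distant times, and so meets a trapping arc.

*The only saddle connections are those inside the plugs.* Any other connection would follow an orbit of $X_0$ without meeting the interior of a trapping arc. It would start and end at old saddles or at endpoints of arcs. By the choice of the endpoints, that orbit of $X_0$ would be an old saddle connection or a closed orbit, traversed in full. Both meet $K$, and hence the interior of an arc.

Thus there are no cycles of connecting orbits, and the zeros of $\widehat X_0$ form a Morse decomposition. By Conley's theorem [Co], in its smooth form [FP], there is a smooth function $L$ on $T^2$ with $\widehat X_0L<0$ off the zeros. Adding small functions that are constant near the zeros, we may assume that $L$ takes distinct values on them.

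Cut $T^2$ along regular levels of $L$ into pieces $S_j$, each containing one zero. Let $\epsilon_j$ be the sign of $\widehat J$ at that zero, and put
$$\vartheta_j=\epsilon_j\theta-ML.$$
For a large constant $M$,
$$d\vartheta_j(\widehat X_0+\widehat J\partial_\theta)=\epsilon_j\widehat J-M\,\widehat X_0L>0\quad\text{on }\Sigma\times S_j.$$
The field is also transverse to the cutting levels. So it is compatible with a layering.

Compatibility is an open condition. With sufficiently close analytic approximations in the plugs, Lemma 4.1 gives the required flow $\mathcal M$. ∎

## 6. Reduction to the universal model

In this section we prove Proposition 3.2.

Write $H=s^*\mathcal G$, and extend $s$ to $\Sigma\times\mathbb R\times T^k$ independently of the coordinate $u\in\mathbb R$. For each $b\in T^k$, the framing identifies $T(\Sigma\times\mathbb R)=\mathbb R^q$ with the normal bundle. Apply (C) to the open manifold $\Sigma\times\mathbb R$, with parameter $b$.

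We obtain a regular structure $\mathcal H$ on $\Sigma\times\mathbb R\times T^k$ that is transverse to the fibres $\Sigma\times\mathbb R\times b$. Frame it by their tangent bundle. Its restriction to the graph $\{u=f(b)\}$ of any function $f$ is homotopic to $H$ as a framed structure.

Pull $\mathcal H$ back under the rescaling $T^k_N\to T^k$. On any fixed band $|u|\le R$, the slope of its leaves is $O(1/N)$, together with its derivatives. Take $R>\max|h|+2$. Lift the model function $h$ periodically to $T^k_N$, and let $H_N$ be the restriction of $\mathcal H$ to the graph of this lift. Uniformly on $\Sigma\times T^k_N$,
$$dH_N=d(\mathrm{id}\times h)+O(1/N).\tag{6.1}$$

Choose a slightly larger cube $D^+\supset D$ in $T^k$. Let $D_j\subset D_j^+$ be the $N^k$ lifts of these cubes, with centres $b_j$. Over $D_j^+$, sliding along the leaves of $\mathcal H$ maps the band $|u|\le R-1$ to the fibre $B_j$ over $b_j$. This map defines $\mathcal H$ there, for the induced analytic structure on $B_j$. It is $C^1$-close to the projection, with error $O(1/N)$ uniformly in $j$.

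By (A), choose an analytic map from $B_j$ to the standard $\Sigma\times\mathbb R$ that is $1/N$-close to the identity in $C^1$. Composing, we find that over $D_j^+$
$$H_N=v_j^*(\Sigma\times\mathbb R),\qquad \|v_j-\mathrm{id}\times h\|_{C^1}=O(1/N).$$
The framing differs from the one pulled back by $v_j$ by a matrix function that is $O(1/N)$-close to the identity.

Use one fixed cut-off function on $D^+$ to deform $v_j$ and this matrix function. We can make the framed structure equal to $H_h$ near every $\Sigma\times D_j$, and (6.1) remains true.

Now perform the homotopy of Proposition 3.1 in every $\Sigma\times D_j$. The result $\mathcal F$ equals $\mathcal M_N$ over the cubes $D_j$. Outside them $\mathcal M_N=H_h$, so (6.1) gives
$$\|d\mathcal F-d\mathcal M_N\|_{C^0}=O(1/N).$$
For large $N$ this is less than $\varepsilon$, and $\mathcal F$ is regular because $\mathcal M$ is. ∎

## 7. Layered flows

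In this section we prove Proposition 3.3. We assume throughout that $F$ is $q$-connected.

### 7.1. Suspensions

Let $R_\alpha$ denote translation of $T^q$ by $\alpha$. We use the following theorem of Arnold and Moser [A, Mo]; see also [He].

**Theorem 7.1.** *Let $\alpha\in\mathbb R^q$ be Diophantine, and let $\rho>0$. Let $g=\mathrm{id}+\hat g$, where $\hat g$ is real, periodic, holomorphic on $\{|\operatorname{Im}z|<\rho\}$ and sufficiently small there. Then*
$$g\circ R_\alpha=R_\lambda\circ\phi\circ R_\alpha\circ\phi^{-1}$$
*for some $\lambda\in\mathbb R^q$ and some analytic diffeomorphism $\phi$. Moreover, $\lambda\to0$ and $\phi\to\mathrm{id}$ in $C^1$ as $\hat g\to0$.*

Let $\widetilde G$ be the group of homotopy classes, with fixed ends, of smooth isotopies of $T^q$ from the identity to an analytic diffeomorphism. The next lemma is Herman's argument, with the isotopies recorded.

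**Lemma 7.2.** *The group $\widetilde G$ is perfect.*

*Proof.* Approximate a given isotopy by an analytic one with the same ends, and subdivide it. Its class becomes a product of classes of straight paths $\mathrm{id}+t\hat g$, with $\hat g$ as small as we wish on a fixed complex strip.

For each factor, Theorem 7.1 gives $g=R_\lambda[\phi,R_\alpha]$. Let $\phi_t$ be the straight path from the identity to $\phi$. The path $R_{t\lambda}[\phi_t,R_\alpha]$ stays $C^1$-close to the identity, so it is homotopic to the straight path to $g$.

The path $[\phi_t,R_\alpha]$ represents a commutator in $\widetilde G$. The path $R_{t\lambda}$ comes from the perfect group $\widetilde{PSL}_2(\mathbb R)^q$, acting on $(\mathbb{RP}^1)^q=T^q$. ∎

**Lemma 7.3.** *Let $\vartheta:T^q\times S^1\to S^1$ be the projection. If two flows $\mathcal F,\mathcal F'$ are positively transverse to its fibres, then $\delta(\mathcal F,\mathcal F')=0$.*

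*Proof.* Identify the normal bundles with $\ker d\vartheta$. By additivity we may take $\mathcal F'$ to be the product flow.

By (A), after a small fibre-preserving isotopy $\mathcal F$ induces the standard analytic structure on one fibre. Its holonomy then defines an element of $\widetilde G$. Write this element as a product of $r$ commutators.

Let $\Omega$ be a surface of genus $r$ with one boundary circle. The $2r$ isotopies define a representation of the free group $\pi_1(\Omega)$ by analytic diffeomorphisms, and they trivialize its suspension. After adjusting the trivialization in a collar, we get a regular structure on $T^q\times\Omega$ that is transverse to the fibres and restricts to $\mathcal F$ on the boundary.

Its difference class with the product foliation lies in $H^{q+1}(T^q\times\Omega;\pi)$ and restricts to $\delta(\mathcal F,\mathcal F')$. Its value on the boundary is zero. ∎

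### 7.2. Cutting along transversals

**Lemma 7.4.** *Let two flows $\mathcal F,\mathcal F'$, directed by $X,X'$, cross a closed hypersurface $Z$ in the same direction. An isotopy supported near $Z$ makes $\mathcal F'$ coincide with $\mathcal F$ near $Z$. During the isotopy, the directing field stays arbitrarily close to the positive cone spanned by $X$ and $X'$.*

*Proof.* By (A), a $C^1$-small isotopy preserving $Z$ makes the two induced analytic structures on $Z$ equal.

Choose a collar in which $X=\partial_s$. Normalize $X'=\partial_s+Y_s$, with $Y_s$ tangent to $Z$, and write its orbits as $(\gamma_s(z),s)$. Let $\rho$ be a function with small support, equal to $s$ near $0$, with $-\varepsilon\le\rho'\le1$. The isotopy
$$(z,s)\mapsto\big(\gamma_{t\rho(s)}^{-1}(z),\,s\big),\qquad t\in[0,1],$$
carries $X'$ to $\partial_s+(1-t\rho')Y_0+o(1)$ as the support shrinks. The coefficient $1-t\rho'$ lies in $[0,1+\varepsilon]$.

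At $t=1$ the new field equals $\partial_s$ near $Z$. The two flows then have the same leaves and the same transverse structure there. ∎

*Proof of Proposition 3.3.* By Lemma 7.4 we may move $\mathcal F'$, through compatible flows, until it agrees with $\mathcal F$ near $\Sigma\times C$. Then $\delta(\mathcal F,\mathcal F')=\sum\delta_j$, where $\delta_j$ is the contribution of $\Sigma\times S_j$.

Fix $j$. Choose a vector field with $d\vartheta_j>0$ on all of $\Sigma\times S$ that directs $\mathcal F$ near $\Sigma\times\partial S_j$. Approximate it by an analytic field and apply Lemma 7.4. This gives a flow $\mathcal A$ that is positively transverse to the fibres of $\vartheta_j$ and equals $\mathcal F$ near $\Sigma\times\partial S_j$.

Extend the restrictions of $\mathcal F$ and $\mathcal F'$ to $\Sigma\times S_j$ by the same flow $\mathcal A$ on the complement. By locality, the difference class of the two extensions is $\delta_j$. Both are positively transverse to the fibres of $\vartheta_j$, so $\delta_j=0$ by Lemma 7.3. ∎

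## 8. Foliations by surfaces

In this section we prove Proposition 3.4. The reduction to wrinkles follows Eliashberg and Mishachev's proof of Thurston's theorem [EM2]. Closing a wrinkle up to a double fold follows the idea of [EGM, Appendix A]. We need a core with a nowhere zero vector field, so we give the details.

### 8.1. Reduction to wrinkles

Let $Q$ be a non-degenerate quadratic form on $\mathbb R^2$. The *standard wrinkle* is the map
$$w(y,z,x)=\big(y,\ z^3-3(1-|y|^2)z+Q(x)\big),\qquad y\in\mathbb R^{q-1},$$
on a neighborhood $O$ of the disc $\Delta=\{|y|^2+z^2\le1,\ x=0\}$. Its differential has regularizations, in the sense of Section 4.2, supported near $\Delta$.

**Theorem 8.1** ([EM1, Theorem 1.5A]). *Let $f$ be a map from an open $(q+2)$-ball to $\mathbb R^q$, and let $e$ be an epimorphism equal to $df$ outside a compact set. Then $f$ can be changed inside a compact set to a map with the following properties.*

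- *It is a submersion outside finitely many disjoint open sets.*
- *On each of these sets it is equivalent to a standard wrinkle, by changes of coordinates in the source and target.*
- *Its regularized differential is homotopic to $e$ through epimorphisms, with compact support.*

Write $H=s^*\mathcal G$. Triangulate $M$ so finely that $s$ maps each simplex into a foliation chart. By the second part of (C), we may assume that $e=dH$ near the codimension-one skeleton, with the chart condition preserved.

Inside each top simplex, $H$ is given by a map to $\mathbb R^q$, and we apply Theorem 8.1. It remains to treat one wrinkle. There the structure is pulled back by $w$ from some analytic structure on a neighborhood of $w(O)$.

### 8.2. Closing up a wrinkle

Let $w_0$ be the restriction of $w$ to the slice $\{x=0\}$. It is a local diffeomorphism off $\partial\Delta$.

In this slice take the boundary of the half-ball $\{z\ge0\}$ of radius slightly larger than $1$, and round its corners. If $q\ge3$, attach a small trivial handle away from $\Delta$. We obtain a closed hypersurface $P$ of the slice that lies in $O$ and agrees with $\{z=0\}$ near $\Delta$. It is diffeomorphic to $S^1$ or to $S^1\times S^{q-2}$, so it has a nowhere zero vector field.

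Choose coordinates $(\sigma,t)\in P\times\mathbb R$ near $P\cup\Delta$ in the slice, equal to $(y,z)$ near $\Delta$, with $P=\{t=0\}$. Extend $3(1-|y|^2)$ to a function $\tau$ on $P$ that is negative off $\Delta$. Near $P\cup\Delta$ we can then write
$$w_0(\sigma,t)=\iota(\sigma,\ t^3-\tau(\sigma)t),$$
where $\iota$ is a local diffeomorphism. We take $\iota$ to be the identity near $w_0(\Delta)$. Elsewhere the formula determines it, since $t\mapsto t^3-\tau t$ is invertible for $\tau<0$.

Put $G=t^3-\tau t+Q(x)$. The maps $w$ and $\iota(\sigma,G)$ agree near $\Delta$, and they agree to first order along $x=0$. So a cut-off at small $|x|$ gives a $C^1$-small deformation of $w$, fixed near $\Delta$, after which $w=\iota(\sigma,G)$ near $P\cup\Delta$. It creates no new singular points.

We now extend the zigzag along all of $P$. Fix a cut-off function $\chi(x)$ with small support, equal to $1$ near $0$. Fix a compactly supported function $\lambda$ with $\lambda(r)=r$ for $|r|\le1$ and $\lambda'\le1$ everywhere. For small $\varepsilon>0$, choose a positive function $\tau_1\ge\tau$ on $P$ such that

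- $\tau_1=\tau$ where $\tau\ge\varepsilon^2$;
- $\tau_1\le\varepsilon^2$ elsewhere.

Define
$$G_s=G-s\,\chi(x)\,(\tau_1-\tau)\,\varepsilon\lambda(t/\varepsilon),\qquad s\in[0,1].$$
For small $\varepsilon$ this deformation is supported in our neighborhood, and $\partial_xG_s\ne0$ for $x\neq0$. Along $x=0$,
$$\partial_tG_s\ \ge\ 3t^2-\tau_1.$$
So $\partial_tG_s>0$ on $\{x=0\}$ outside the set $\Delta_1=\{3t^2\le\tau_1,\ x=0\}$. Consequently the maps $(\sigma,G_s)$ have a continuous family of regularizations supported near $\Delta_1$.

Near each point of $\Delta_1$ we have either $|t|<\varepsilon$ or $\tau_1=\tau$. Hence $G_1=t^3-\tau_1t+Q(x)$ near $\Delta_1$. Put $r=\sqrt{\tau_1/3}$, and substitute $t=rz$ and $x=r^{3/2}\hat x$. Then
$$G_1=r^3\big(z^3-3z+Q(\hat x)\big),\qquad\Delta_1=P\times I.$$
Absorb the factor $r^3$ into $\iota$. These changes of coordinates carry regularizations to regularizations.

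The structure is now regular away from $P\times I$. Near $P\times I$ it has the form required by Proposition 4.3, where $B$ carries the analytic structure pulled back by $\iota$. That proposition makes it regular, with the required homotopy of epimorphisms. ∎

## 9. Discussion

**An example.** Let $M$ be a K3 surface, and let $L$ be a complex line bundle on it with $c_1(L)^2=-24$. The bundle $L\oplus L^{-1}$ has $w_2=0$, Euler number $24$ and $p_1=-48$. By the Dold–Whitney classification it is isomorphic to $TM$ as a real bundle. Theorem 1.3 therefore gives a real-analytic foliation of $M$ by surfaces, whose normal bundle has $p_1=-24$.

**Codimension one.** The assumption $q\ge2$ provides the circle direction $\theta$. It is used twice: to make $\partial_\theta+W$ nowhere zero, and to view each layer as part of a suspension. Theorem 1.1 fails for $q=1$, and Theorem 1.3 fails for $2$-plane fields on $S^3$. Our method does not decide whether $H_2(F_1^\omega;\mathbb Z)$ vanishes.

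**Higher degrees.** Together with Thurston's theorem, Theorem 1.1 shows that for $q\ge2$ the map $B\Gamma_q^\omega\to B\Gamma_q^\infty$ induces isomorphisms on homotopy groups up to degree $q+1$. We do not know whether it is a homotopy equivalence. Lemma 7.3 uses only the first homology of the analytic diffeomorphism group of the torus, and the next degree would seem to require information about the second.
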